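\documentclass[10pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsubsection]{Remark}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fa}{\mathfrak a}
\newcommand{\wt}{\widetilde}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\res}{{\rm res}}

\begin{document}
\title{Weak factorization of birational maps in large characteristic}
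\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a birational map between smooth projective varieties of dimension $n$ over an algebraically closed field factors into blowings up and down along smooth centers, provided that the characteristic exceeds an explicit constant depending only on $n$. The main step is a resolution of singularities in large characteristic that preserves the smooth locus and is functorial for smooth surjections, hence equivariant.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Factorization and functorial resolution}
Let $k$ be an algebraically closed field of characteristic $p>0$. A {\em weak factorization} of a birational map of smooth varieties expresses it as a composition of blowings up along smooth centers and their inverses. In characteristic zero weak factorizations exist by \cite{W2} and \cite{AKMW}. We show that they exist in characteristic $p$ once $p$ is large compared with the dimension. For $n\ge1$ set
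\begin{equation}\label{constants}
c_1=3\cdot n!\,(6n)^n,\quad c_2=n2^n,\quad c_3=4(n+2)c_1c_2^2,\quad N(n)=c_3^{\,2^{n+1}-2}.
\end{equation}

\begin{theorem}[See Section \ref{Sec:proof}]\label{Th:factor}
Assume that $p>N(n+1)$. Let $\phi\colon X_1\dashrightarrow X_2$ be a birational map of smooth projective $k$-varieties of dimension $n$ which is an isomorphism on an open set $U$. Then $\phi$ is a composition
$$X_1=V_0\dashrightarrow V_1\dashrightarrow\dots\dashrightarrow V_l=X_2,$$
where the $V_i$ are smooth and projective, and each arrow or its inverse is the blowing up of a smooth center disjoint from $U$.
\end{theorem}

The bound does not involve the degrees of the varieties or of the map. We deduce the theorem from the following one.

\begin{theorem}[See Theorem \ref{Th:schemes}]\label{Th:res}
Assume that $p>N(n)$. Let $X$ be a $k$-variety of dimension at most $n$, and $Z\subsetneq X$ a closed set containing its singular locus. There is a projective birational morphism $X'\to X$ such that

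(i) $X'$ is smooth, the preimage of $Z$ is a simple normal crossings divisor, and the morphism is an isomorphism over $X\smallsetminus Z$.

(ii) The construction commutes with smooth surjective morphisms. Every action of a smooth algebraic group on $(X,Z)$ lifts to $X'$.
\end{theorem}

\subsection{Earlier work}
Factorization for surfaces is classical. In higher dimension and positive characteristic, Abramovich and Temkin \cite[Theorem 1.3.3(2)]{AT} proved it conditionally on functorial resolution and on principalization by smooth blowings up. We know of no earlier unconditional theorem covering all dimensions.

Threefolds can be resolved in every characteristic \cite{CP}. Very recently Perry and Schreieder \cite{PS} sketched a proof that resolutions exist when $p$ is large compared with the dimension. They also report an anonymous Lean proof of resolution in every characteristic; other announcements are \cite{Hu,Ti}. We use none of these works and have not compared our arguments with theirs. Existence of resolutions is not known to imply factorization: the birational cobordism has to be resolved equivariantly and without changing its two smooth ends. Theorem \ref{Th:res} provides this, and Proposition \ref{Prop:toric} removes the need for principalization.

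\subsection{Background}\label{Sec:background}
Besides standard facts on multiplicities, intersection numbers and tame ramification, we use four results.

(a) {\em Factorization in characteristic zero} \cite[Theorem 1.3.3(1)]{AT}. Let $X$ be smooth over $\mathbb Q$ and $I$ an ideal with smooth birational blowing up. Then $Bl_IX\to X$ has a weak factorization whose terms are blowings up of ideals $J_i$ on $X$, trivial outside $V(I)$. The $J_i$ and the centers commute with smooth surjections.

(b) {\em Destackification} \cite[Theorem 1.2]{Be}. Consider a smooth tame stack with diagonalizable stabilizers and an ordered simple normal crossings divisor. There is a sequence of smooth blowings up and root stacks after which the coarse space is smooth and the total divisor has simple normal crossings on it. It is functorial for smooth stabilizer preserving morphisms.

(c) {\em Toroidal resolution} \cite[Theorem 3.4.9]{IT}. A toroidal pair is resolved by normalized blowings up of monomial ideals, functorially for strict smooth morphisms.

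(d) {\em Equivariant charts} \cite[Theorem 4.1]{AHR}. If a torus acts on a Deligne--Mumford stack of finite type over $k$, then, after an isogeny of the torus, each closed point has an equivariant affine \'etale neighborhood. We also use Luna's slice theorem for linearly reductive groups, for which see the same paper.

\subsection{Some tools}
The proof of Theorem \ref{Th:res} alternates between two operations.

The first is a local and canonical form of Albanese's method of projecting from singular points (see \cite{Ab}, and \cite{Mu} for the related local inequalities). It bounds, in terms of $n$ alone, the degree and the order of the discriminant of a local projection to $\A^n$. Its termination rests on a relative form of the asymptotic Lech inequality of \cite{HMQS}, which we prove using Frobenius as in \cite{HMQS,Tu}.

The second lowers these bounded invariants by weighted blowings up. Its ingredients come from the methods of Jung and Zariski, from Hironaka's trick, from Villamayor's use of characteristic polynomials \cite{Vi}, and from \cite{ATW,W3}.

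The centers of these blowings up are singular, so their extended Rees algebras have to be resolved in turn. These may again have dimension $n$ and unbounded singularities. The key point, Proposition \ref{Prop:type}, is that they are nevertheless closer to being toric: a larger torus acts, or more characters are weights of boundary monomials. The principle that canonical blowings up make a torus action toroidal by supplying new boundary divisors is that of torification \cite{AdJ,AKMW}.

\subsection{Further directions}
We prove nothing about factorization for $p\le N(n+1)$, and we have not tried to optimize the constant. We also do not obtain principalization by blowings up with smooth centers.

\section{Pairs and their modifications}

\subsection{Pairs}

\subsubsection{Conventions}
Schemes and stacks are of finite type over $k$, except for their localizations and completions and for the $\mathbb Q$-schemes in Section \ref{Sec:factor}. A {\em pair} $(X,D)$ is a normal Deligne--Mumford stack $X$ with a nowhere dense closed {\em boundary} $D$ such that $X\smallsetminus D$ is smooth. A smooth morphism of pairs is required to pull back the boundary to the boundary.

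Closed points of two pairs $X,X'$ are {\em equivalent} if they are the images of one point under smooth morphisms of pairs $X\leftarrow Y\to X'$. Two pairs are {\em equivalent} if each closed point of either is equivalent to a point of the other.

\subsubsection{Weighted blowings up}\label{Sec:weighted}
For an ideal $I$ on $X$ and an integer $d$ prime to $p$, let $\wt X$ be the normalization of $\Spec_X\cO_X[t,It^{-d}]$. It has a $\Gm$-action. Its {\em vertex} is the zero locus of $It^{-d}$. The {\em blowing up of $I^{1/d}$} is the quotient stack by $\Gm$ of the complement of the vertex. Equivalently, it is the normalized $d$-th root stack of the exceptional divisor of $Bl_IX$.

A {\em modification} of a pair is a finite sequence of such blowings up, the ideals being trivial outside the successive preimages of $D$. It is a {\em resolution} if the result is smooth and its boundary is given as an ordered simple normal crossings divisor. A modification of a scheme $X$ has diagonalizable stabilizers, and its coarse space is projective over $X$.

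\subsection{Functoriality}
We consider classes of pairs defined by conditions on the equivalence classes of closed points. A rule $\cF$ assigning a modification to each scheme in such a class is {\em functorial} if it commutes with smooth surjections.

\begin{lemma}\label{Lem:funct}
Let $\cF$ be functorial.

(i) If $X$ and $X'$ are equivalent and $X\leftarrow Y\to X'$ are smooth morphisms of pairs, then $\cF(X)$ and $\cF(X')$ have the same pullback to $Y$.

(ii) $\cF$ extends to Deligne--Mumford stacks and is equivariant for smooth groups.

(iii) Let $X\leftarrow Y\to S$ be smooth morphisms of pairs and $S^\circ$ the image of $Y$. The pullback of $\cF(X)$ to $Y$ descends to $S^\circ$. If a torus $T$ acts on the pair $S$, it extends equivariantly to $TS^\circ$.
\end{lemma}
\begin{proof}
For (i), choose $Y'$ smooth and surjective over both $X$ and $X'$ and apply functoriality to $Y\sqcup Y'$. For (ii), use an \'etale presentation, respectively the two maps $G\times X\to X$. For (iii), apply (i) and (ii) to $X'=X\sqcup TS^\circ$.
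\end{proof}

\section{Bounded singularities}\label{Sec:bounded}
In this section we fix an integer $N<p$ and set $d=N!$.

\subsection{Projections}

\subsubsection{Logarithmic order}
Let $x$ be a closed point of a smooth scheme with a simple normal crossings divisor, whose branches at $x$ have equations $b=(b_1,\dots,b_l)$. The {\em logarithmic order} of $f$ is the order of $f$ modulo $(b)$, and $\ini(f)$ is the initial form of $f$ modulo $(b)$. If the logarithmic order is at least $a$, then applying fewer than $a$ logarithmic derivations to $f$ gives a function vanishing at $x$.

\subsubsection{Marked pairs}
A {\em marked pair} $(X,B,E)$ is a pair whose boundary is the union of an ordered family $B$ of effective Cartier divisors and a reduced Weil divisor $E$. Let $x$ be a closed point, let $n=\dim_xX$, and replace $X$ by its henselization at $x$.

A {\em projection} at $x$ is a system of parameters $h=(b,h')$, where $b=(b_1,\dots,b_l)$ are equations of the members of $B$ through $x$. It defines a finite morphism to the henselization $Y$ of $\A^n$ at the origin. Let $e(h)$ be its degree. Put $dh=dh_1\wedge\dots\wedge dh_n$, let $\delta_h$ be an equation of the divisor
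$$h_*(\dv(dh)+E),$$
and let $m(h)$ be the logarithmic order of $\delta_h$. If $dh=0$ set $m(h)=\infty$. By purity, $h$ is \'etale where $\delta_h\neq0$.

We say that $x$ is {\em $N$-bounded} if $e(h)+m(h)\le N$ for some $h$. We call $h$ {\em transversal} if $h'$ generates a reduction of the maximal ideal of $\cO_X/(b)$. The degree $e(h)$ is at least the multiplicity of the intersection cycle of the $b_i$. By Rees's theorem, equality holds exactly when $h$ is transversal.

\begin{lemma}\label{Lem:semi}
Let $h$ be a projection at $x$ with $m(h)<\infty$.

(i) There is a transversal projection $g$ with $e(g)\le e(h)$ and $m(g)\le m(h)$.

(ii) For closed points $y$ in an \'etale neighborhood of $x$, the invariants $e$ and $m$ of the projection $h-h(y)$ at $y$ are at most those of $h$.
\end{lemma}
\begin{proof}
Spread $h$ out to a finite morphism of \'etale neighborhoods. Its degree and its divisor at $h(y)$ are sums of contributions of the points of the fiber, and logarithmic order is upper semicontinuous. This proves (ii).

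For (i), choose a transversal $(b,g')$ and put $h_a=(b,h'+a(g'-h'))$, which is transversal for general $a\in k$. Then $(h_a,a)$ is a projection of $X\times\A^1$ at $(x,0)$. Its ramification divisor restricts to that of $h_a$ on each slice, since $X$ is smooth in codimension one. Push-forward commutes with restriction to a slice. So semicontinuity in $a$, as in (ii), shows that $g=h_a$ works for general $a$.
\end{proof}

\subsection{Independence of the projection}

\subsubsection{Arcs}
An {\em ambient space} is a closed embedding of $X$ into a smooth $M$ with an ordered simple normal crossings divisor restricting to $B$. These exist locally. Choose coordinates $(b,y)$ of $M$ at $x$. An {\em arc} is a point $z$ of $M$ with values in the valuation ring of $\overline{k((\pi))}$, centered at $x$, with all $b_i(z)\ne0$. Around $z$ we use the coordinates
$$\xi=(b/b(z)-1,\ y-y(z)),$$
and write $|z'-z|=\max_i|\xi_i(z')|$ when this is less than $1$. This distance does not depend on $(b,y)$. All radii below lie in the value group.

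Expand a function as $f=\sum f_\alpha(z)\xi^\alpha$, where the $f_\alpha\in\cO_M$ are its logarithmic Hasse derivatives. If $f$ has logarithmic order $a$ at $x$, put
$$r_f(z)=\max_{|\alpha|<a}|f_\alpha(z)|^{1/(a-|\alpha|)}.$$
For $s<1$, we have $r_f(z)\le s$ if and only if $|f|\le s^a$ on the disc $|z'-z|\le s$. Moreover, if $r_f(z)<|c|<1$, then substituting $c\xi$ for $\xi$ in $c^{-a}f$ gives a series with integral coefficients and reduction $\ini(f)$.

\subsubsection{The radius of a projection}\label{Sec:radius}
Let $h$ be a projection of degree $e$. For $w\in\fm_x$ let $T^e+\sum c_jT^{e-j}\in\cO_Y[T]$ be its characteristic polynomial. Transversality is equivalent to each $c_j$ having logarithmic order at least $j$, for all $w$.

Assume $h$ is transversal. Lift it to $M$ and complete it to coordinates $(h,w_1,w_2,\dots)$. For any $w$ that can serve as one of the $w_i$, the function $\chi_w=w^e+\sum c_jw^{e-j}$ on $M$ has logarithmic order $e$.

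Let $\Theta$ be the tangent cone of $X\cap\{b=0\}$. The zero set of $\ini(\chi_w)$ is the preimage of $(h',w)(\Theta)$. Since $h'$ is finite on $\Theta$, the forms $\ini(\chi_w)$, for all such $w$, have common zero set $\Theta$. Put
$$r'_h=\max_i r_{\chi_{w_i}},\qquad r_h=\max(r'_h,r_{\delta_h}).$$

\begin{proposition}\label{Prop:indep}
If $x$ is $N$-bounded, then $e(h)$, $m(h)$ and the function $r_h$ are the same for all transversal projections $h$ and all choices of coordinates.
\end{proposition}
\begin{proof}
We know this for $e=e(h)$, and $e<p$. Let $h,g$ be transversal.

{\sc Step 1: \em finiteness of $m$.} By Lemma \ref{Lem:semi} some transversal projection has finite $m$, so it is \'etale at the generic points of $X\cap\{b=0\}$, and $E$ avoids these points. At these points $b$ generates the maximal ideal. The residue extensions for $g$ have degree less than $p$. Hence $g$ is \'etale there too, and $m(g)<\infty$.

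{\sc Step 2: \em the radius $r'$.} The roots of the characteristic polynomial of $w$ are the values of $w$ on a fiber of $h$. So $r'_h(z)\le s$ is equivalent to the condition
$$(*)\qquad\text{every arc $z'$ of $X$ with $|h(z')-h(z)|\le s$ satisfies $|z'-z|\le s$.}$$
In particular $r'_h$ does not depend on the $w_i$, and $r_{\chi_w}\le r'_h$ for all $w$.

Assume $(*)$, and let $z'$ be an arc of $X$ with $s<|z'-z|=|c|<1$. The reduction of $\xi(z')/c$ is a nonzero vector killed by all $\ini(\chi_w)$, so it lies in $\A^l\times\Theta$. The linear part of $g$, written in the coordinates $\xi$, does not vanish on such a vector. Thus $|g(z')-g(z)|=|c|>s$. This proves $(*)$ for $g$. By symmetry $r'_h=r'_g=:r'$.

{\sc Step 3: \em rescaling.} Fix $z$ and $c$ with $r'(z)<|c|\le1$. After a finite extension they are defined over $O=k[[\pi]]$. Substituting $c\xi$ for $\xi$ defines $\Spec O[[\xi]]\to M$, and similarly $\cY=\Spec O[[\eta]]\to Y$ around $h(z)$. Both are flat after inverting $\pi$, and the first does not depend on the coordinates.

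Let $\nu=(\nu_1,\nu_2)$ be the rank two valuation of $O[[\eta]]$ for which $\nu_1$ is the $\pi$-adic order and $\nu_2(f)$ is the order of the reduction of $f/\pi^{\nu_1(f)}$. For $c=1$ we have $\nu_2(\delta_h)=m(h)$. For $|c|<1$ we have $\nu_2(\delta_h)=m(h)$ exactly when $r_{\delta_h}(z)<|c|$. So it suffices to prove that $\nu_2(\delta_h)$ is independent of $h$.

Let $\cX\subset\Spec O[[\xi]]$ be the closure of the generic fiber of the preimage of $X$. The rescaled $\chi_{w_i}$ are Weierstrass polynomials of degree $e$ whose reductions have order $e$. Therefore $\cX\to\cY$ is finite, its generic fiber is the base change of $h$, and $\eta$ generates a reduction of the maximal ideal of the special fiber.

Let $Z_h$ be the closure in $\cX$ of the pullback of $\dv(dh)+E$ to the generic fiber. By the projection formula, $\nu_2(\delta_h)$ is the multiplicity of the special fiber of the cycle $Z_h$. Denote by $\zeta$ the coordinates obtained from $g$ as $\eta$ was from $h$, and let $\varphi=\det(\partial\zeta/\partial\eta)$. Then $Z_g-Z_h$ is the horizontal part of $\dv\varphi$, so
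$$\nu_2(\delta_g)-\nu_2(\delta_h)=\nu_2({\rm Nm}_{\cX/\cY}\,\varphi),$$
where the first term is computed in $O[[\zeta]]$.

{\sc Step 4: \em tameness.} Let $\nu'$ extend $\nu$ to the function field of a component of $\cX$. The extension has degree less than $p$, so it is tame.

The derivations $\theta=\eta_1\partial/\partial\eta_j$ satisfy $\nu(\theta f)\ge\nu(f)$ for all $f$. This property passes to unramified extensions and to totally ramified Kummer extensions of degree prime to $p$, hence to $\nu'$. Also $\nu'(\zeta_i)\ge\nu(\eta_1)$, because $\zeta_i$ is integral over $(\eta)$ modulo $\pi$. Thus $\nu'(\varphi)\ge0$, and $\nu({\rm Nm}\,\varphi)\ge0$.

The extensions of $\nu_1$ are the valuations centered at the generic points of the special fiber of $\cX$, so they are the same for $h$ and $g$. By symmetry $\varphi$ is a unit for each of them. Hence $\nu_1({\rm Nm}\,\varphi)=0$ and $\nu_2({\rm Nm}\,\varphi)\ge0$. Exchanging $h$ and $g$ gives the required equality.
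\end{proof}

\subsection{The center}
At an $N$-bounded point we now write $e(x)$, $m(x)$, $r(z)$, and $\mu(x)=e(x)+m(x)$. By Lemma \ref{Lem:semi}, the $N$-bounded points form an open set on which $\mu$ is upper semicontinuous. Using $h\times{\rm id}$ on $X\times\A^1$, we see that boundedness and $\mu$ are invariant under smooth morphisms. We have $\mu(x)=1$ exactly when $X$ is smooth at $x$, $B$ has simple normal crossings there, and $x\notin E$. Otherwise $m(x)>0$.

\begin{corollary}\label{Cor:center}
Assume that all points of $X\subseteq M$ are $N$-bounded and that $\max\mu>1$. Let $\Sigma$ be the locus where $\mu$ is maximal. There is a unique integrally closed ideal $\fr\subset\cO_M$ with zero set $\Sigma$ such that $|\fr(z)|=r(z)^d$ for all arcs centered on $\Sigma$.
\end{corollary}
\begin{proof}
Arcs detect integral closure. So $\fr$ is unique, and it suffices to construct it \'etale-locally at $x\in\Sigma$. Take the integral closure of the ideal generated by the $f_\alpha^{d/(a-|\alpha|)}$, $|\alpha|<a$, where $f$ is $\delta_h$ or one of the $\chi_{w_i}$ and $a$ is its logarithmic order at $x$.

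A nearby point $y$ is a zero of this ideal if and only if $y\in X$ and $h-h(y)$ is a transversal projection at $y$ with invariants $e(x),m(x)$. By Lemma \ref{Lem:semi} and Proposition \ref{Prop:indep}, this means that $y\in\Sigma$. In that case the same functions $f$ compute $r$ at $y$.
\end{proof}

\subsubsection{Change of ambient space}\label{Sec:change}
Form $\wt M$ from $\fr^{1/d}$ as in \S\ref{Sec:weighted}. It is a pair with boundary $B\cup\{t=0\}$.

Its formation commutes with smooth base change on $M$ that preserves $\max\mu$. Re-embedding $X$ in $M\times\{0\}\subset M\times\A^1$ replaces $r$ by $\max(r,|w|)$, so over $\Sigma$ it replaces $\wt M$ by $\wt M\times\A^1$. Two ambient spaces $M,M'$ are locally dominated smoothly by a third, namely $\{b=\lambda b'\}\subset M\times M'\times\Gm^l$. Consequently the spaces $\wt M$ for different choices are related by smooth morphisms. The equivalence classes of their points over $x\in\Sigma$ depend only on the equivalence class of $x$ as a point of a marked pair.

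\section{A functorial Albanese method}
Our aim is to make all points $N(n)$-bounded.

\subsection{Multiplicity and colength}

\subsubsection{Notation}\label{Sec:notation}
Let $X$ be a normal affine variety of dimension $n$ and $\eta$ a point of codimension $\gamma\ge2$, with local ring $(A,\fm,\kappa)$. Let $I$ be a nonzero ideal, $S=\bigoplus I^a$, $X_0=\Proj S$ and $H=\cO_{X_0}(1)$. Let $X_0^\circ\subset X_0$ be the complement of the preimage of the closure of $\eta$.

Intersection numbers are computed on a sufficiently high normal projective modification $Z$ of $\Spec A$. A prime cycle is {\em vertical} if it lies in the closed fiber, and a cycle is {\em horizontal} if it has no vertical component. An {\em $r$-cycle} is one whose closure over $X$ has dimension $r+n-\gamma$. Degrees are taken over $\kappa$, and nef means nef on the closed fiber.

If line bundles $P_i$ and $P'_i$ are identified off the closed fiber, and $Y$ is an $r$-cycle, then
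$$(P_1\cdots P_r-P'_1\cdots P'_r)Y=\sum_iP'_1\cdots P'_{i-1}(P_i-P'_i)P_{i+1}\cdots P_rY$$
is well defined, because the $P_i-P'_i$ are vertical divisors. The usual rules apply, as one sees on a compactification. In particular this number is nonnegative if all the bundles are nef, $Y$ is effective, and each $P_i-P'_i$ is effective and contains no component of $Y$.

For an integer $j$ put $V_0=I^jA$ and $L_0=V_0\cO_Z=jH$.

\begin{lemma}\label{Lem:Lech}
Let $Y$ be an effective horizontal $r$-cycle on $X_0$, $r\ge1$, of multiplicity at most $\Lambda\ge1$ at all closed points of $X_0^\circ$. For each sufficiently large $j$ there is a constant $C_j$ such that every ideal $V'\subseteq V_0$ of finite colength $\ell$ in $V_0$ satisfies
$$(L_0^r-L'^r)Y\le c_1\Lambda\ell+C_j,\qquad L'=V'\cO_Z.$$
\end{lemma}
\begin{proof}
Let $Q$ be the direct sum of the homogeneous coordinate rings of the components of $Y$, repeated according to their coefficients. Let $\mathcal Q$ be its sheaf on $X_0$. Put $r'=r+n-\gamma$. For a power $q$ of $p$, grade the Frobenius push-forward $F^q_*Q$ by $\frac1q\mathbb Z$. Choosing generic generators gives an exact sequence
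\begin{equation}\label{Frob}
\bigoplus_{i=0}^{p-1}Q(-b-i/p)^{\oplus p^{r'}}\longrightarrow F^p_*Q\longrightarrow T\longrightarrow0
\end{equation}
with $b\ge0$ and $\dim T\le r'$.

By Noether normalization there is a constant $C$ such that $F^q_*T$ is generated by $Cq^{r'}$ elements, and its sheaves are locally generated by $Cq^{r'-1}$ elements. After localizing at $\eta$ the generators can be chosen homogeneous, of degrees bounded independently of $q$.

{\sc Step 1: \em local generators.} Let $g_q(x)$ be the number of generators of $F^q_*\mathcal Q$ at a closed point $x$. By (\ref{Frob}), the upper semicontinuous functions $g_q/q^{r'}+2C/q$ decrease with $q$. Their limit is the Hilbert--Kunz multiplicity, which is at most the multiplicity. By quasi-compactness we can fix $q_0\ge n+2C$ with $g_{q_0}\le(\Lambda+1)q_0^{r'}$ on $X_0^\circ$.

Each of the $q_0$ summands of $F^{q_0}_*Q$, indexed by the degrees modulo $\mathbb Z$, defines a sheaf locally isomorphic to $F^{q_0}_*\mathcal Q$. By a dimension count, it is generated on $X_0^\circ$ by $(\Lambda+1)q_0^{r'}+n$ general elements of one large degree.

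{\sc Step 2: \em colengths in $S$.} From now on localize at $\eta$, and regard $V'$ as a submodule of $S_j$. For a graded module $P$ put
$$\lambda_u(P)=\sum_{u\le a<u+1}\ell_A\big((P/V'P)_a\big).$$
This is subadditive in right exact sequences. We claim that $\lambda_u(S)\le c\ell$ for $j\le u\le2j$ and $j$ large, where $c=(6n)^n$.

Indeed, $I$ has a reduction with $\gamma$ generators, so $S$ is finite over $A[T_1,\dots,T_\gamma]$ with $T_i\in S_1$. For $j\le a\le2j$, the module $S_a$ is then spanned by multiples of monomials $T^\alpha$ with $a-j/2\le|\alpha|\le a$. Round the exponents down to multiples of $\lfloor j/2\gamma\rfloor$. At most $c$ monomials arise, all of degree at least $a-j$. Choosing a divisor $m_i$ of degree $a-j$ of each, we get $S_a=\sum m_iS_j$. So $(S/V'S)_a$ is a quotient of $(V_0/V')^c$.

{\sc Step 3: \em the upper bound.} The quotient of $F^{q_0}_*Q$ by the elements chosen in Step 1 has finite length in each large degree. Hence for $j$ large and $3j/2\le u\le2j$,
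$$\lambda_u(F^{q_0}_*Q)\le q_0^{r'+1}\big((\Lambda+1+n/q_0)c\ell+C'_j\big),$$
with $C'_j$ independent of $V'$.

Apply $F^q_*$ to (\ref{Frob}). Passing from $q$ to $pq$ increases the bound for $\lambda_u/q^{r'+1}$ by at most $Cc\ell/q$, and raises the lower end of the range of $u$ by at most $(b+1)/q$. Summing the two geometric series gives
$$\lambda_{2j}(F^q_*Q)\le q^{r'+1}(3\Lambda c\ell+C'_j)\qquad(q\ge q_0).$$

{\sc Step 4: \em the lower bound.} Since $[\kappa:\kappa^q]=q^{n-\gamma}$ and $V'^{[q]}\subseteq V'^q$,
$$\lambda_{2j}(F^q_*Q)\ge q^{n-\gamma}\sum_{v=jq}^{jq+q-1}\ell_A(V_0^qQ_v/V'^qQ_v).$$
Filter each module on the right by the $V_0^{q-a}V'^aQ_v$, and put $G=L_0-L'$. By Serre vanishing on the blowings up of $V'$ on the components of $Y$, the length of the $a$-th quotient is, for $a$ and $q$ large, a polynomial in $a,q,v$. Its part of top degree $r-1$ is
$$G\,\big((q-a)L_0+aL'+vH\big)^{r-1}Y/(r-1)!.$$
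Dropping the nef term $vH$ and summing over $a$, we see that each length above is at least $q^r(L_0^r-L'^r)Y/r!-O(q^{r-1})$. Now compare with Step 3 and let $q\to\infty$.
\end{proof}

\subsubsection{Projection from points}\label{Sec:points}
Let $V\subseteq V_0$ have finite colength. Put $X^\flat=Bl_{V_0V}\Spec A$, $L=V\cO_Z$ and $U=L_0+L$. Let $y_1,\dots,y_s$ be closed points of $X^\flat$, and let $V^{(t)}\subseteq V$ consist of the sections of $V\cO_{X^\flat}$ vanishing at $y_1,\dots,y_t$. Assume that $y_t$ is not a base point of $V^{(t-1)}$.

Put $L^{(t)}=V^{(t)}\cO_Z$, $G=L-L^{(s)}$ and $U'=U-G$. For a cycle $Y$ on $Z$ with push-forward $Y^\flat$ on $X^\flat$, set
$$\varepsilon(Y)=\sum_t[\kappa(y_t):\kappa]\,{\rm mult}_{y_t}Y^\flat.$$

\begin{lemma}\label{Lem:gain}
Let $Y$ be a prime $r$-cycle on $Z$, $r\ge1$. If $Y\not\subseteq G$ then $\varepsilon(Y)\le c_2(U^r-U'^r)Y$. If $Y\subseteq G$ then $\varepsilon(Y)\le c_2U^rY$.
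\end{lemma}
\begin{proof}
Put $P_t=U+L^{(t)}$, and let $G_t$ be the divisor on $Z$ cut out by the maximal ideal of $y_t$. Since $U$ is very ample on $X^\flat$, the bundle $P_{t-1}-G_t$ is nef. Since $P_{t-1}$ is trivial near $G_t$, the $t$-th term of $\varepsilon(Y)$ equals $(P_{t-1}^r-(P_{t-1}-G_t)^r)Y$. Also $G_t\le P_{t-1}-P_t$. So this term is at most $(P_{t-1}^r-P_t^r)Y$ as long as $Y$ is not in the base locus of $V^{(t)}$.

If $Y\not\subseteq G$, summing gives $\varepsilon(Y)\le\sum_aG\,P_0^aP_s^{r-1-a}Y$. As $2U-P_0$ and $U+U'-P_s$ are nef, this is at most $r2^{r-1}(U^r-U'^r)Y$.

Otherwise, let $t$ be the first index for which $Y$ lies in the base locus of $V^{(t)}$. The $t$-th term is at most $P_{t-1}^rY$, and the later points do not lie on $Y^\flat$. So $\varepsilon(Y)\le P_0^rY\le2^rU^rY$.
\end{proof}

\subsubsection{Polar divisors}
The {\em Wronskian} of rational functions $s_0,\dots,s_n$ is the $n$-form $s_0^{n+1}d(s_1/s_0)\wedge\dots\wedge d(s_n/s_0)$. It is alternating and $k$-multilinear. The Wronskians of elements of an ideal $\fa$ generate, on $Bl_\fa X$, the product of $\fa^{n+1}$ with the image of $\Omega^n_{Bl_\fa X}$ in the rational forms. For $\fa=I$ denote this image by $\Omega_0$.

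\begin{lemma}\label{Lem:Bertini}
Suppose that $X_0$ is normal and all points of $X_0^\circ$ are $N$-bounded for a marking with $B=\emptyset$. Then $\Omega_0\otimes H^{2n+1}$ has a section whose divisor has multiplicity at most $(n+1)N$ at every closed point of $X_0^\circ$.
\end{lemma}
\begin{proof}
Choose a finite dimensional subspace of $I$ embedding $X_0$ in a projective space. Let $\Gamma$ be spanned by the products of a Wronskian of its elements with $n$ further elements.

At a closed point $x$, a general linear projection $h$ is transversal. So $\Gamma$ contains sections $\omega,\omega h_1,\dots,\omega h_1^n$, where both $\dv\omega$ and $\dv h_1$ have multiplicity at most $N$ at $x$. By Rees's formula, ${\rm mult}_x\dv f$ is a positive linear combination of the values $v(f)$ of the Rees valuations of $\fm_x$.

If ${\rm mult}_x\dv\sigma>(n+1)N$, then $v(\sigma/\omega)>nv(h_1)$ for one of these $v$. This condition defines a linear subspace of $\Gamma$ meeting the span of the $\omega h_1^i$ trivially, hence of codimension at least $n+1$. So the constructible set of such pairs $(x,\sigma)$ does not dominate $\Gamma$.
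\end{proof}

\subsection{The algorithm}

\begin{theorem}\label{Th:Albanese}
Assume $p>N(n)$. On the class of pairs $(X,D)$ all of whose points are equivalent to points on pairs of dimension at most $n$, there is a functorial normalized blowing up $X'\to X$ such that the new boundary $D'$ is a divisor and all points of $(X',\emptyset,D')$ are $N(n)$-bounded.
\end{theorem}
\begin{proof}
{\sc Step 1: \em the construction.} Put $N_0=1$, $\Lambda_\gamma=c_3N_{\gamma-1}$ and $N_\gamma=\Lambda_\gamma^2$, so that $N_n=N(n)$. For $\gamma=0,\dots,n$ we construct an ideal $I$ with zero set $D$ such that the points of its normalized blowing up which are not $N_\gamma$-bounded have image of codimension greater than $\gamma$ in $X$. For $\gamma=n$ there are then no such points. For $\gamma=0$ take the ideal of $D$.

Suppose $I$ works for $\gamma-1$. Replacing it by the integral closure of the least suitable power, assume that $X_0=Bl_IX$ is normal. Given $j$, start from $V_0=I^j$. Let $X_i$ be the normalized blowing up of $V_0V_i$. In the locus of points of $X_i$ that are not $N_\gamma$-bounded, let $W_i$ be the reduced union of the components whose image has codimension $\gamma$. Let $V_{i+1}\subseteq V_i$ consist of the sections of $V_i\cO_{X_i}$ vanishing on $W_i$.

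We will show that for every large $j$ some $W_i$ is empty. Take the least $j$ for which this happens, and replace $I$ by the resulting $V_0V_i$. All these operations commute with smooth surjections.

The process only changes $X_0$ over the closures of finitely many points $\eta\in D$ of codimension $\gamma$, and termination can be checked at each of them. There are none with $W_0\ne\emptyset$ if $\gamma=1$. Passing to an equivalent pair and shrinking, we may therefore assume that we are in the situation of \S\ref{Sec:notation}, with all points of $X_0^\circ$ being $N_{\gamma-1}$-bounded. (If $\dim X<n$ the constants only improve.) Put $\ell_i=\ell_A(V_i/V_{i+1})$, which is positive while $W_i\neq\emptyset$. We must bound $\sum\ell_i$.

{\sc Step 2: \em a functional.} On $Z$, put $L_i=V_i\cO_Z$ and $U_i=L_0+L_i$. Let $\cW_i$ be the line bundle generated by the Wronskians of $V_0V_i$, and $E$ the reduced preimage of $D$. The $\cW_i$ are nef, decrease with $i$, and agree off the closed fiber. Furthermore
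\begin{equation}\label{wronsk}
\cW_0=U_0^{\otimes(n+1)}\otimes\Omega_0\cO_Z,\qquad \cW_i\supseteq U_i^{\otimes(n+1)}\otimes\Omega_0\cO_Z.
\end{equation}
Differences of the expressions
$$\Phi_i=2U_i^\gamma+(\cW_i+E)U_i^{\gamma-1}$$
are well defined and independent of $Z$.

{\sc Step 3: \em unbounded points have large multiplicity.} Fix $i$. Choose closed points $x_1,\dots,x_s$ of the fiber of $W_i$ over $\eta$ whose images $y_t\in X^\flat$ are as in \S\ref{Sec:points}, with $V=V_i$ and $V^{(s)}=V_{i+1}$. Then $\ell_i\le\sum[\kappa(y_t):\kappa]$. Take general $s_0,\dots,s_n$ in a large finite dimensional subspace of $V_0V_i$. Their Wronskian defines a horizontal divisor $P\in|\cW_i|$.

We claim that the multiplicities of $X^\flat$, $P^\flat$ and $E^\flat$ at $y_t$ add up to more than $\Lambda=\Lambda_\gamma$. Suppose not. Spread out over $X$, let $y'$ be a general $k$-point in the closure of $y_t$, and let $x'\in W_i$ lie over it. The multiplicities at $y'$ are the same as at $y_t$. The functions $s_a/s_0$, minus their values, generate a reduction of $\fm_{y'}$. They form a projection $h$ at $x'$ with $e(h)\le\Lambda<p$.

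Off the closed fiber $X_i=X^\flat$, so the horizontal part of $\dv(dh)$ is the image of $P$. The vertical prime divisors lie in the image of $E$, and their coefficients in $\dv(dh)$ are less than $\Lambda$, by tameness. The projection formula gives
$$e(h)+m(h)\le{\rm mult}\,X^\flat+{\rm mult}\,P^\flat+\Lambda\,{\rm mult}\,E^\flat\le\Lambda^2,$$
contradicting $x'\in W_i$. Thus $\varepsilon(Z)+\varepsilon(P)+\varepsilon(E)\ge\Lambda\ell_i$.

{\sc Step 4: \em each step lowers $\Phi$.} Put $G=U_i-U_{i+1}$. Write $E=E'+E''$, where $E''$ consists of the components contained in $G$. Then $E''U_{i+1}^{\gamma-1}\le GU_{i+1}^{\gamma-1}\le U_i^\gamma-U_{i+1}^\gamma$. Also $(\cW_i-\cW_{i+1})U_{i+1}^{\gamma-1}\ge0$. Hence
$$\Phi_i-\Phi_{i+1}\ge(U_i^\gamma-U_{i+1}^\gamma)+(U_i^{\gamma-1}-U_{i+1}^{\gamma-1})(P+E')+U_i^{\gamma-1}E''.$$
By Lemma \ref{Lem:gain} and Step 3, the right side is at least $\Lambda\ell_i/c_2$. Writing $\ell=\ell_A(V_0/V_i)$, we obtain
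\begin{equation}\label{lower}
\Phi_0-\Phi_i\ge4(n+2)c_1c_2N_{\gamma-1}\,\ell.
\end{equation}

{\sc Step 5: \em the total decrease.} Let $\sigma$ be a section as in Lemma \ref{Lem:Bertini}. Let $Y$ be the horizontal part of the sum of $\dv\sigma$ and the boundary on $X_0$. Its multiplicities on $X_0^\circ$ are at most $(n+2)N_{\gamma-1}$, and it does not depend on $j$.

By (\ref{wronsk}), $(\cW_0-\cW_i)U_i^{\gamma-1}\le(n+1)(U_0^\gamma-U_i^\gamma)$, and $\cW_0=\dv_Z\sigma+(n+1)U_0-(2n+1)H$. An effective vertical divisor $F$ satisfies $(U_0^{\gamma-1}-U_i^{\gamma-1})F\le U_0^{\gamma-1}F$, and the last number depends only on the image of $F$ in $X_0$. Therefore
$$\Phi_0-\Phi_i\le(2n+4)(U_0^\gamma-U_i^\gamma)+(U_0^{\gamma-1}-U_i^{\gamma-1})Y+C,$$
with $C$ independent of $i$. On effective horizontal $r$-cycles, expanding gives $U_0^r-U_i^r\le c_2(L_0^r-L_i^r)$. Applying Lemma \ref{Lem:Lech} to $X_0$ and $Y$, we get for large $j$
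$$\Phi_0-\Phi_i\le3(n+2)c_1c_2N_{\gamma-1}\,\ell+C'.$$
Together with (\ref{lower}) this bounds $\ell$.
\end{proof}

\section{Functorial resolution}

\subsection{Types}

\subsubsection{Models}
A {\em model} is a pair $(S,D)$ with $S$ an irreducible affine variety, together with an action of a torus $T$ preserving $D$. A {\em monomial} is a semi-invariant unit on $S\smallsetminus D$. The {\em type} of the model is $(n,\tau,\rho)$, where $n=\dim S$, $\tau$ is the dimension of a general orbit, and $\rho$ is the rank of the group of weights of monomials. Thus $0\le\rho\le\tau\le n$.

Order types lexicographically by $(n,-\tau,-\rho)$. Let $\mathcal C(\nu)$ be the class of pairs all of whose closed points are equivalent to points on models of type at most $\nu$. All pairs of dimension at most $n$ lie in $\mathcal C(n,0,0)$.

The least type of dimension $n$ is $(n,n,n)$. Its models are the toric varieties with their full toric boundary: the monomials span the character space, so each toric divisor is a zero or a pole of one of them.

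\subsubsection{Preservation of type}\label{Sec:preserve}
A functorial modification takes $\mathcal C(\nu)$ into itself. Indeed, by Lemma \ref{Lem:funct}(iii) it is locally induced by equivariant modifications of invariant open subsets of models. These have equivariant affine \'etale charts by \S\ref{Sec:background}(d), with the same $n$ and $\tau$, and monomials pull back to monomials. If the modification comes with a functorial marking, the torus preserves the marking on these charts.

\subsection{Lowering $\mu$}

\subsubsection{The construction}\label{Sec:step}
Let $(X,B,E)$ be $N$-bounded with $N<p$ and $\max\mu>1$, and suppose that at most $n$ members of $B$ pass through any point. Embed an affine \'etale cover of $X$ in an ambient space $M$ with the same property. Give $\A^n$ the coordinate hyperplanes as boundary.

Away from $\Sigma$, the points of $\wt M$ are equivalent to points of $\A^n$. So by \S\ref{Sec:change} the equivalence class of $\wt M\sqcup\A^n$ depends only on that of $(X,B,E)$. {\em Assume that it belongs to a class with a functorial resolution.}

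Apply this resolution, and then take $d$-th roots of all members of the boundary divisor. Denote the result on $\wt M$ by $\wt M^+$. Form $\wt X$ from $(\fr\cO_X)^{1/d}$, and pull the centers back along $\wt X\to\wt M$ to get a modification $\wt X^+$. Mark it by the pullback $B^+$ of the boundary of $\wt M^+$ and the strict transform $E^+$ of $E$.

By Lemma \ref{Lem:funct}, this is $\Gm$-equivariant and independent of the choices. Removing the preimage of the vertex, dividing by $\Gm$ and descending from the cover, we obtain a functorial modification $(X^+,B^+,E^+)$ of $X$.

\begin{proposition}\label{Prop:drop}
All points of $X^+$ are $N$-bounded, and $\max\mu$ is strictly smaller on $X^+$ than on $X$.
\end{proposition}
\begin{proof}
Let $q\in\wt X^+$ be a closed point over $x\in X$, not over the vertex. Work \'etale-locally with a transversal projection $h\colon X\to Y$ at $x$, with invariants $e,m$ and $\delta=\delta_h$.

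{\sc Step 1: \em the base of the projection.} Suppose $x\in\Sigma$. Since $e<p$ we may choose the coordinates $w_i$ of trace zero. Let $c_{ij}$ be the coefficients of their characteristic polynomials. The roots have average zero, so condition $(*)$ is equivalent to $|w_i(z)|\le s$ together with $|c_{ij}|\le s^j$ on the disc of radius $s$ around $h(z)$.

Thus $\fr$ is the integral closure of $(w)^d+\fr_Y$, where $\fr_Y\subset\cO_Y$ is generated by the $f_\alpha^{d/(a-|\alpha|)}$, $|\alpha|<a$, for
$$(f,a)=(\delta,m)\quad\text{and}\quad(f,a)=(c_{ij},j).$$
If $x\notin\Sigma$, put $\fr_Y=\cO_Y$.

In both cases $\wt M\to\wt Y$ is smooth, with relative coordinates $w_i/t$, and $\wt X\to\wt Y$ is finite. By Lemma \ref{Lem:funct}(iii), $\wt M^+$ is pulled back from a resolution $\wt Y^+$ of $\wt Y$. We obtain a finite morphism $h^+\colon\wt X^+\to\wt Y^+$ of degree $e$.

{\sc Step 2: \em derivations.} Let $\partial$ be $b_i\partial/\partial b_i$ or $\partial/\partial h'_i$. We claim that $t\partial$ is a logarithmic derivation of $\wt Y^+$.

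The substitution $b_i\mapsto b_i(1+ts)$, respectively $h'_i\mapsto h'_i+ts$, defines a morphism to $Y$ from an \'etale neighborhood $Q$ of $\wt Y\times\{0\}$ in $\wt Y\times\A^1$. By Taylor's formula the pullback of $\fr_Y$ is divisible by $t^d$, so the morphism lifts to $\wt Y$. The lift is the identity for $s=0$, so after shrinking $Q$ it is a smooth morphism of pairs. By Lemma \ref{Lem:funct}(i), it induces the same resolution of $Q$ as the projection does. Differentiating at $s=0$ proves the claim.

{\sc Step 3: \em the new discriminant.} Put $\delta'=\delta/t^m$. Some product of $m$ derivations $\partial$ takes $\delta$ to a unit, so the corresponding product of the $t\partial$ takes $\delta'$ to a unit. Hence $\delta'$ has logarithmic order at most $m$ at $h^+(q)$.

Before we took roots, the ramification along the boundary divisors was tame with indices dividing $d=N!$. By Abhyankar's lemma $h^+$ is unramified at their generic points. Off the boundary, $h^+$ is a smooth base change of $h$. So $\delta'$ is an equation of $h^+_*(\dv(dh^+)+E^+)$. By Lemma \ref{Lem:semi}, $q$ is $N$-bounded with $e(q)\le e$ and $m(q)\le m$.

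{\sc Step 4: \em strict decrease.} It remains to exclude $e(q)=e$ and $m(q)=m$ when $x\in\Sigma$. In that case $q$ is alone in its fiber and $h^+$ is transversal at $q$. The $w_i/t$ have trace zero, so they vanish at $q$. By \S\ref{Sec:radius}, the $c_{ij}/t^j$ have logarithmic order at least $j$, while $\delta'$ has logarithmic order $m$.

For $|\alpha|<a$, the function $f_\alpha/t^{a-|\alpha|}$ is obtained from $f/t^a$ by applying a polynomial of degree $|\alpha|$ in the $t\partial$, with coefficients in $k[t]$. By Step 2 all these functions vanish at $q$. So $q$ lies over the vertex, a contradiction.
\end{proof}

\subsection{The type of the Rees algebra}

\begin{proposition}\label{Prop:type}
Let $(X,B,E)$ be $N$-bounded with $2<N<p$ and $\max\mu>1$. Suppose that it is a model of type $(n,\tau,\rho)$ whose torus $T$ preserves the marking. Then every closed point of $\wt M$ over $x\in\Sigma$ is equivalent to a point on a model of type either smaller than $(n,\tau,\rho)$ or equal to $(n,n,n)$.
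\end{proposition}
\begin{proof}
We may assume that $T$ acts faithfully, and we freely invert semi-invariants that do not vanish at $x$. By \S\ref{Sec:change} we may choose $M$. Take it to be $T$-equivariant and affine, with semi-invariant $b_1,\dots,b_l$. Then $\fr$ is $T$-stable.

{\sc Step 1: \em maximal contact.} The ideal $\fr_1=\{f:f^d\in\fr\}$ is $T$-stable. Choose semi-invariants $u_i\in\fr_1$ giving a basis of its image in $\fm_x/(\fm_x^2,b)$. After shrinking, $H=V(u)$ is smooth, irreducible, $T$-stable and transversal to $B$.

Complete $(b,u)$ to coordinates $(b,v,u)$. They define an \'etale-local retraction $\varpi\colon M\to H$. We have $|z-\varpi z|=|u(z)|\le r(z)$, and the description by discs shows that $r(z')\le\max(r(z),|z'-z|)$. Hence $r(z)=\max(|u(z)|,r(\varpi z))$. So $\wt M$ is \'etale-locally smooth over the space $\wt H$ formed from $(\fr\cO_H)^{1/d}$. This is a model for $T\times\Gm$, with boundary $\{tb_1\cdots b_l=0\}$, containing $H\times\Gm$ as a dense open set.

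Let $W$ be the tangent space of $H\cap\{b=0\}$ at $x$. Let $h$ be any transversal projection, and let $f$ be $\delta_h$ or some $\chi_w$, of logarithmic order $a$. The derivatives of $f$ of order $a-1$ lie in $\fr_1$. As $a<p$, it follows that $\ini(f)$ is invariant under translation by $W$.

So $\Theta$ is $W$-invariant and $h'$ is injective on $W$. Since $\ini(\delta_h)$ is not constant, $h'(W)$ is a proper subspace. Thus $\dim H\le n-1$.

If $\dim H<n-1$, then $\dim\wt H<n$. If $T$ acts on $H$ with finite kernel, then the general orbits of $\wt H$ have dimension $\tau+1$. In both cases the type drops. So assume that $\dim H=n-1$ and that the largest subtorus $K\subseteq T$ acting trivially on $H$ is nontrivial.

{\sc Step 2: \em an invariant fibration.} The $b_i$ are $K$-invariant, and we may choose $v$ to be $K$-invariant. Consider $\psi=(b,v)\colon X\to\A^{n-1}$.

The cone $\Theta/W$ is a finite union of lines. So $h=(b,v,u_0)$ is transversal for a general linear combination $u_0$ of the $u_i$. For this $h$, the $W$-invariant form $\ini(\delta_h)$ is a nonzero multiple of $u_0^m$. Consequently $\psi^{-1}(0)$ is a curve near $x$, and at its points near $x$ other than $x$ the morphism $\psi$ is smooth and $E$ is absent. In particular $\psi$ is dominant. Its general fibers are curves containing the $K$-orbits, so $K\cong\Gm$.

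{\sc Step 3: \em the structure of $X$.} Write $\cO(X)=\bigoplus A_i$ according to $K$-weights, and localize $A_0$ at the image of $x$. The closed fiber of $X\to Q=\Spec A_0$ consists of $x$ and finitely many orbits with $x$ in their closure. Along these orbits $\psi$ is smooth and $E$ is absent.

Suppose that positive weights occur. Then $\Proj\bigoplus_{i\ge0}A_i\to Q$ is projective, surjective and has finite closed fiber, so it is finite. Its ring consists of invariant rational functions integral over $A_0$. Since $X$ is normal, it is an isomorphism. So there is exactly one such orbit $O$ on which some function $f$ of positive weight $i$ is nonzero, and $X_f$ has invariant ring $A_0$.

The stabilizer of a point of $O$ acts trivially on the base and on the fiber of the smooth morphism $\psi$. Being linearly reductive, it acts trivially on $X$, so it is trivial. Therefore $X_f$ has a unit $x_1$ of weight one. Since $x_1^i/f\in A_0$, the function $x_1$ is regular on $X$. It follows that $X_f=Q\times\Gm$, that $A_i=A_0x_1^i$ for all $i\ge0$, and that $Q\to\A^{n-1}$ is \'etale at the closed point.

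The same applies to negative weights. Up to inverting $K$, there are two possibilities:
$$\cO(X)=A_0[x_1]\qquad\text{or}\qquad\cO(X)=A_0[x_1,x_2]/(x_1x_2-g),$$
where $g\in A_0$ is a nonzero nonunit.

{\sc Step 4: \em conclusion.} In the first case $\mu(x)>1$ forces $x\in E$. As $E$ is invariant and avoids $O$, it is $\{x_1=0\}$. With $X$ as its own ambient space we get $r=|x_1|$. Then $\wt M$ is smooth, with a normal crossings boundary having at most $n$ branches. Its points are equivalent to points of type $(n,n,n)$.

In the second case every invariant prime divisor through $x$ contains one of the two orbits, so $x\notin E$.

Suppose that some monomial of $X$ has $K$-weight $i\ne0$. It is $g'x_1^i$ with $g'$ in the fraction field of $A_0$. For a prime factor $g_0$ of $g$, its orders along $\{x_1=g_0=0\}$ and $\{x_2=g_0=0\}$ differ. So $g_0$ is one of the $b_j$ up to a unit, and we may assume $g=b^\alpha$. Use the ambient coordinates $(b,v,x_1,x_2)$ and the projection $(b,v,x_1+x_2)$. Then $\delta=(x_1+x_2)^2-4b^\alpha$ and $\chi_{x_1-x_2}=(x_1-x_2)^2-\delta$, so $r=\max(|x_1|,|x_2|,|b^\alpha|^{1/2})$. Hence $\wt M$ is smooth over the normalization of $\Spec k[b,t,b^\alpha/t^2]$. This is toric of dimension at most $n$ with its full boundary, so again we obtain type $(n,n,n)$.

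Finally, suppose that all monomials of $X$ are $K$-invariant. Near $x$ each of them is a Laurent monomial in $b$ times a semi-invariant unit. Such a unit restricts to a semi-invariant unit of the same weight on $H$, after lifting to $M$ and shrinking. So all weights of monomials of $X$ occur on $\wt H$, and the monomial $t$ has a new independent weight. General orbits of $\wt H$ have dimension $(\tau-1)+1$. Thus $\wt H$ has type $(n,\tau,\rho')$ with $\rho'>\rho$.
\end{proof}

\subsection{Main resolution theorems}

\begin{theorem}\label{Th:stacks}
If $p>N(n)$, the class $\mathcal C(n,0,0)$ has a functorial resolution.
\end{theorem}
\begin{proof}
We construct one on $\mathcal C(\nu)$ by induction on $\nu=(n,\tau,\rho)$. In dimension zero there is nothing to do.

Let $\nu=(n,n,n)$. The points equivalent to points on pairs of dimension less than $n$ form an open set. Resolve it by induction, extending each center by schematic closure. This is a functorial modification. By \S\ref{Sec:preserve} the result is toroidal over the remaining points, hence everywhere. Apply \S\ref{Sec:background}(c). Then blow up the strata of the normal crossings boundary in order of decreasing codimension, which makes it an ordered simple normal crossings divisor.

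Let $\nu>(n,n,n)$. Apply Theorem \ref{Th:Albanese} to get an $N(n)$-bounded marked pair. Suppose that $\max\mu>1$. By \S\ref{Sec:preserve} and Proposition \ref{Prop:type}, the pair $\wt M\sqcup\A^n$ lies in $\mathcal C(\nu')$, where $\nu'$ is the predecessor of $\nu$. So the construction of \S\ref{Sec:step} applies, and it lowers $\max\mu$ by Proposition \ref{Prop:drop}. Everything done so far is functorial, so \S\ref{Sec:preserve} applies again and we can repeat. After finitely many steps $\mu=1$ everywhere, and we have a resolution.
\end{proof}

\begin{theorem}\label{Th:schemes}
Assume $p>N(n)$. Consider reduced schemes $X$ with a nowhere dense closed set $Z$ containing the singular locus, whose normalization, with the preimage of $Z$, lies in $\mathcal C(n,0,0)$. There are projective morphisms $X'\to X$ satisfying (i) and (ii) of Theorem \ref{Th:res}.
\end{theorem}
\begin{proof}
Normalize, apply Theorem \ref{Th:stacks}, destackify by \S\ref{Sec:background}(b), and take the coarse space. By functoriality, destackification does nothing over the smooth scheme $X\smallsetminus Z$. A smooth surjection induces stabilizer preserving morphisms of the stacks, and coarse spaces commute with flat base change. This gives functoriality, and equivariance follows as in Lemma \ref{Lem:funct}.
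\end{proof}

When $Z$ is the singular locus we write $X^\res$ for $X'$. Lemma \ref{Lem:funct} holds for this rule, with the same proof.

\section{Factorization}\label{Sec:factor}

\subsection{Locally toric morphisms}
A birational morphism $Y\to X$ of smooth varieties is {\em locally toric} if, \'etale-locally on $X$, it is the pullback of a toric modification of $\A^n$ under an \'etale map. We factor such morphisms by importing the combinatorics from characteristic zero. The use of coordinate changes to glue toric constructions follows \cite{AKMW,W2}.

\begin{proposition}\label{Prop:toric}
In any characteristic, a projective locally toric birational morphism $f\colon Y\to X$ of smooth varieties has a weak factorization. Its terms are projective over $X$, and its centers lie over the locus where $f$ is not an isomorphism.
\end{proposition}
\begin{proof}
Write $Y=Bl_IX$ with $I=f_*\cO(-F)$ for a suitable exceptional divisor $F$. Call coordinates $x_1,\dots,x_n$ at a closed point {\em adapted} if they come, by translation, from a toric chart. Over the completed local ring the exceptional valuations $v$ are then monomial, and $I$ is given by inequalities $v\ge a_v$. So $I$ is monomial. Let $\fa$ be the ideal on $\A^n_{\mathbb Q}$ with the same exponents. Its blowing up is smooth, since this depends only on the exponents.

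{\sc Step 1: \em the exponents.} Let $x'$ be other adapted coordinates at the same point. After renumbering, $x_j$ occurs in the expansion of $x'_j$ for every $j$. Then $v(x'_j)\le v(x_j)$ for each exceptional $v$. Both $\sum v(x'_j)$ and $\sum v(x_j)$ equal the log discrepancy of $v$, so $v(x'_j)=v(x_j)$. Hence $\fa$ is well defined up to permutation, and finitely many $\fa$ occur on $X$. Moreover, $v(x^\beta)\ge v(x_j)$ for every monomial $x^\beta$ occurring in $x'_j$.

{\sc Step 2: \em characteristic zero.} Apply \S\ref{Sec:background}(a) to the disjoint union of all the $(\A^n_{\mathbb Q},\fa)$. By the argument of Lemma \ref{Lem:funct}, the ideals $J_i(\fa)$ and the centers are torus invariant, and are compatible with every \'etale correspondence respecting the ideals $\fa$. In particular the $J_i(\fa)$ are monomial, and their formation commutes with permuting variables and with setting variables equal to $1$. The same exponents define ideals $J_i$ and a weak factorization on each toric chart of $X$.

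{\sc Step 3: \em gluing.} It remains to show that $x$ and $x'$ define the same ideal $J_i$. Let $x^\beta$ occur in $x'_j$. Over $\mathbb Q$, the substitution $x_j\mapsto x_j+x^\beta$ is \'etale at the origin, and by Step 1 it preserves $\fa$ there. So it preserves $J_i(\fa)$.

Binomial coefficients are nonzero in $\mathbb Q$. Hence replacing one factor $x_j$ by $x^\beta$ in a monomial of $J_i(\fa)$ gives a monomial of $J_i(\fa)$. Now in characteristic $p$, every monomial in the expansion of $x'^\alpha$ arises from $x^\alpha$ by such replacements. So the ideal defined by $x'$ is contained in the one defined by $x$, and by symmetry they are equal.

Thus the $J_i$ descend to $X$, and their blowings up are smooth. Consecutive ones are related, \'etale-locally on $X$, by blowing up a smooth center. After discarding its divisorial components, the center is the locus where the morphism is not an isomorphism, so it is globally defined.
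\end{proof}

\subsection{Proof of Theorem \ref{Th:factor}}\label{Sec:proof}
We follow the cobordism method of \cite{W1,AKMW}. Resolving the closure of the graph by Theorem \ref{Th:schemes}, we reduce to the case where $\phi$ is a morphism. Then $X_1=Bl_IX_2$ with $I$ trivial on $U$.

{\sc Step 1: \em a smooth cobordism.} Let $W$ be the blowing up of $X_2\times\mathbb P^1$ along $V(I)\times\{0\}$, with its $\Gm$-action. The strict transform of $X_2\times\{0\}$ is $X_1$. Both it and $X_2\times\{\infty\}$ are smooth Cartier divisors, so $W$ is smooth along them. Since $p>N(n+1)$, we can form $W^\res$. It is a smooth projective $\Gm$-variety with source $X_1$ and sink $X_2$, and over $U$ it equals $U\times\mathbb P^1$.

{\sc Step 2: \em variation of quotients.} Twisting the linearization of an ample line bundle by rational characters gives geometric invariant theory quotients
$$X_1=Y_0\to Z_1\leftarrow Y_1\to\dots\to Z_s\leftarrow Y_s=X_2.$$
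They are normal and projective over $X_2$, and all the arrows are isomorphisms over $U$.

By Luna's slice theorem, \'etale-locally on $Z_i$ the corresponding semistable locus is pulled back from $\Gm\times^\Gamma V$, where $V$ is a representation of a subgroup scheme $\Gamma\subseteq\Gm$. This is a toric variety on which $\Gm$ acts through the torus. So $Y_{i-1}\to Z_i\leftarrow Y_i$ is, \'etale-locally on $Z_i$, an \'etale pullback of a toric diagram.

{\sc Step 3: \em crossing a wall.} Let $G_i$ be the normalized closure of the graph of $Y_{i-1}^\res\dashrightarrow Y_i^\res$. By Lemma \ref{Lem:funct}(iii), on the charts of Step 2 the varieties $Y_{i-1}^\res$ and $Y_i^\res$ are pulled back from toric modifications. So is $G_i$, and by the same lemma so is $G_i^\res$. Thus
$$Y_{i-1}^\res\longleftarrow G_i^\res\longrightarrow Y_i^\res$$
are projective locally toric morphisms of smooth varieties, and they are isomorphisms over $U$. Factor each of them by Proposition \ref{Prop:toric}. Since $Y_0^\res=X_1$ and $Y_s^\res=X_2$, concatenating these factorizations proves the theorem. \qed

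\end{document}
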